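\documentclass[11pt]{article}
\usepackage[cm]{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\cD}{\mathcal D}
\newcommand{\dbar}{\overline\partial}

\begin{document}

\centerline{\bf SHARP CURVATURE ESTIMATES FOR THE K\"AHLER-RICCI FLOW}
\centerline{\bf ON MINIMAL ELLIPTIC SURFACES}
\bigskip

{\footnotesize \tableofcontents}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

Since the work of Cao \cite{Ca}, the K\"ahler-Ricci flow has served as a way of producing canonical metrics. On a compact K\"ahler manifold $X$, the normalized flow
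\begin{equation}\label{flow}
\frac{\partial\tilde\omega}{\partial t}=-\Ric(\tilde\omega)-\tilde\omega,\qquad \tilde\omega(0)=\omega_0,
\end{equation}
exists for all time exactly when $K_X$ is nef \cite{TiZ}. Song and Tian \cite{ST1} studied it on a minimal elliptic surface $f:X\to\Sigma$ of Kodaira dimension one. They proved that $\tilde\omega(t)$ converges as a current to $f^*\omega_\infty$, where $\Ric(\omega_\infty)=-\omega_\infty+\omega_{WP}$ on the set of regular values. They also bounded the metric and its scalar curvature on compact sets disjoint from the singular fibres, and they conjectured smooth convergence on such sets and global Gromov-Hausdorff convergence.

Both conjectures are now theorems, in fact in all dimensions when $K_X$ is semi-ample. For convergence and Ricci bounds away from the singular fibres, see Fong-Zhang \cite{FZ}, Tosatti-Weinkove-Yang \cite{TWY}, Jian-Song \cite{JS} and Hein-Lee-Tosatti \cite{HLT}. Gromov-Hausdorff convergence, without a rate, was proved by Song-Tian-Zhang \cite{STZ} for elliptic surfaces and by Lee-Tosatti-Zhang \cite{LTZ} in general.

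Much less is known about the curvature near the singular fibres. The scalar curvature is bounded on all of $X$ by Song-Tian \cite{ST2}, and it converges uniformly by L.~Zhang and Z.L.~Zhang \cite{ZZ}. Tosatti and Y.~Zhang \cite{ToZ} showed that on an elliptic surface the full curvature stays bounded if and only if every singular fibre is a multiple of a smooth curve. To our knowledge, the rate of blow-up in the other cases was not known, and neither was a global bound for the Ricci curvature, even from below (cf.\ \cite[\S1]{LTZ}).

In this paper we settle these questions for surfaces and find the exact rate of Gromov-Hausdorff convergence. Let $j:\Sigma\to\mathbf{CP}^1$ be the $j$-invariant of the fibres and $d_\infty$ the distance on $\Sigma$ defined by $\omega_\infty$. We write $a\asymp b$ if $C^{-1}b\le a\le Cb$.

\begin{theorem}\label{main}
Let $f:X\to\Sigma$ be a minimal K\"ahler elliptic surface of Kodaira dimension one, with arbitrary singular fibres. For every initial K\"ahler metric, the solution of (\ref{flow}) has the following properties, with constants depending only on $(X,\omega_0)$.
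\begin{enumerate}
\item On all of $X\times[0,\infty)$,
$$|\Ric(\tilde\omega(t))|_{\tilde\omega(t)}\le C,\qquad |R(\tilde\omega(t))+1|\le Ce^{-t/6}.$$
\item For all large $t$,
$$\sup_X|\Rm(\tilde\omega(t))|_{\tilde\omega(t)}\asymp
\begin{cases}
1&\text{if all singular fibres are of type }mI_0,\\
e^t&\text{if $j$ is constant and some singular fibre is not of type }mI_0,\\
te^t&\text{if $j$ is not constant.}
\end{cases}$$
\item For all large $t$,
$$d_{GH}\big((X,\tilde\omega(t)),(\Sigma,d_\infty)\big)\asymp
\sup_{x,y\in X}\big|d_{\tilde\omega(t)}(x,y)-d_\infty(f(x),f(y))\big|\asymp
\begin{cases}
e^{-t/2}&\text{if $j$ is constant,}\\
\sqrt t\,e^{-t/2}&\text{otherwise.}
\end{cases}$$
\end{enumerate}
\end{theorem}

\begin{remark}
In part 2, the upper bound in the first case and the lower bound in the second come from \cite{ToZ}. In the third case, the unnormalized flow is an immortal Ricci flow on a closed four-manifold whose Ricci curvature decays like $1/t$, while its full curvature tends to infinity like $\log t$.
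\end{remark}

The method also applies to surfaces of general type, and so it covers every immortal solution in complex dimension two.

\begin{theorem}\label{all}
On any compact K\"ahler surface with $K_X$ nef, every solution of (\ref{flow}) has uniformly bounded Ricci curvature. If $K_X$ is big but not ample, then $\sup_X|\Rm(\tilde\omega(t))|\asymp e^t$ for large $t$.
\end{theorem}

For surfaces of general type, Gromov-Hausdorff convergence is due to Guo-Song-Weinkove \cite{GSW}. Lott \cite{Lo} gave bi-Lipschitz models for the flow on some of them, and Deruelle-Ozuch \cite{DO} constructed immortal flows that form orbifold singularities.

Our main tool is a local form of the fact that an exact $(1,1)$-form on a surface has square zero. It compares the flow with a model metric in an integral sense, and it needs no initial closeness. The models build on work on Ricci-flat $K3$ surfaces: the Ooguri-Vafa metric \cite{OV} as used by Gross-Wilson \cite{GW} and Chen-Viaclovsky-Zhang \cite{CVZ}, and the negative charges used by Foscolo \cite{Fo}. To pass to pointwise bounds we use a relative volume comparison, in the spirit of \cite{STZ,JS}, and we exclude ALE bubbles by their homology, in the spirit of \cite{CLW}.

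\section{Preliminaries}

\subsection{The unnormalized flow}

We write $dd^c=i\partial\dbar$, $\Delta=\tr_\omega dd^c$ and $R=\tr_\omega\Ric$. We work with
$$\omega=\omega(t)=t\,\tilde\omega(\log t),\qquad \partial_t\omega=-\Ric(\omega).$$
Unless stated otherwise, norms, balls and volumes refer to $\omega(t)$, and $t$ is large. Positive constants $C,c,\delta$ do not depend on $t$. \emph{Bounded geometry} means uniform bounds on the curvature and its derivatives, and a uniform lower bound on the injectivity radius. We fix a smooth function $\phi:\mathbf R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

Let $X$ be a minimal K\"ahler surface of Kodaira dimension $\kappa\in\{1,2\}$. Let $\chi\in-2\pi c_1(X)$ be a multiple of the pullback of the Fubini-Study form from the canonical model, and let $\mu$ be a smooth volume form with $dd^c\log\mu=\chi$.

\begin{theorem}[\cite{ST2,Zh}]\label{ST}
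If $\omega^2=t^\kappa e^u\mu$, then $|u|+t\,(\tr_\omega\chi+|\nabla u|^2+|R|)\le C$ on $X$.
\end{theorem}

Every real $(1,1)$-form $\xi$ satisfies
\begin{equation}\label{square}
2\xi^2=\big((\tr_\omega\xi)^2-|\xi|^2\big)\omega^2.
\end{equation}
Theorem \ref{ST} and the Chern-Weil formulas for $c_1^2$ and $c_2$ therefore give
\begin{equation}\label{L2}
\int_X|\Rm|^2\omega^2\le C,\qquad\text{and}\qquad \int_X|\Ric|^2\omega^2=\int_XR^2\omega^2\le \frac Ct\quad\text{if }\kappa=1.
\end{equation}

Bamler \cite[Proposition 5.2, Theorems 6.1 and 8.1]{Ba} proved that the pointed Nash entropy $\mathcal N_{x,t}(r^2)$ is non-increasing in $r$, and that $|B(x,r)|\asymp r^4\exp\mathcal N_{x,t}(r^2)$ if $|R|\le cr^{-2}$ on $X\times[t-Cr^2,t]$; see also \cite[\S3]{JS}. Hence
\begin{equation}\label{BG}
\frac{|B(x,r')|}{r'^4}\ge c\,\frac{|B(x,r)|}{r^4}\qquad\text{for }0<r'\le r\le c\sqrt t.
\end{equation}

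\subsection{Elliptic fibrations}

Until Section \ref{general} we assume $\kappa=1$. After a translation of time in (\ref{flow}), the fibres $X_s$ have $\omega(t)$-area $2\pi$. We identify forms on the base with their pullbacks. The standard facts used below can be found in \cite[Chapters III and V]{BHPV} and \cite{He}.

Restrict $f$ to a small disc about a point of $\Sigma$. If the central fibre has multiplicity $m>1$, pass to the normalized base change of degree $m$, which is an unramified cover of the total space. We obtain a fibration $f:U\to D$ without multiple fibres. Here $D$ is a disc with coordinate $s$, $|s|<1/e$, and $f$ is smooth over $s\ne0$. We call $U$ a \emph{chart}, and we take its data to be defined over a slightly larger disc. By $U'$ we denote the part of $U$ over a smaller concentric disc, which we shrink finitely many times without comment. Finitely many sets $U'$ cover $X$.

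The monodromy of $U$ is infinite if and only if $j$ has a pole at $0$, that is, $X_0$ is of type $I_b$ or $I_b^*$ with $b\ge1$. Put
$$(T,\ell)=(1,1)\ \text{ for finite monodromy},\qquad (T,\ell)=\Big(\log\frac1{|s|},\ \frac1{\sqrt{\log t}}\Big)\ \text{ for infinite monodromy}.$$
The imaginary part of the reduced period of $X_s$ is comparable to $T$. There is a nowhere vanishing holomorphic $2$-form $\Omega$ on $U$, and by Kodaira's table of periods
\begin{equation}\label{alpha}
\alpha:=\frac1{4\pi}f_*(\Omega\wedge\overline\Omega)\asymp T|s|^{2\beta-2}\,i\,ds\wedge d\bar s,\qquad \tfrac16\le\beta\le1.
\end{equation}
We have $\beta=1$ for $I_b$ and $\beta=1/2$ for $I_b^*$. We measure the distance to the central fibre by
$$\rho=\sqrt t\,|s|^\beta.$$

Write $\omega^2=te^w\Omega\wedge\overline\Omega$, so that $\Ric=-dd^cw$. Then
\begin{equation}\label{w}
|w|+t|\nabla w|^2+t|\nabla s|^2\le C\quad\text{on }U.
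\end{equation}
Indeed, $t|\nabla s|^2+|s|^2$ is a subsolution of the heat equation, and it is bounded on $\partial U$ by Theorem \ref{ST}. Also $w-u$ is a fixed smooth function of $s$. In particular, the preimages of two fixed disjoint circles in $D$ are at distance at least $c\sqrt t$, and (\ref{BG}) holds for balls centred in $U'$.

The next lemma is a version of the $\partial\dbar$-lemmas of \cite[\S4]{GW} and \cite{He}.

\begin{lemma}\label{translate}
Let $\omega_1,\omega_2$ be cohomologous closed real $(1,1)$-forms on $U$ with fibre area $2\pi$. There is an automorphism $\Upsilon$ of $U$, preserving $f$ and $\Omega$, such that $\omega_2-\Upsilon^*\omega_1$ is $dd^c$-exact.
\end{lemma}

\begin{proof}
Write $\omega_2-\omega_1=d(\gamma+\bar\gamma)$, with $\gamma$ a $\dbar$-closed $(0,1)$-form. The current $f_*(\Omega\wedge\gamma)$ is $\dbar$-closed, so it equals $-2\pi h\,ds$ with $h$ holomorphic on $D$. The holomorphic vector field $Z$ defined by $i_Z\Omega=h\,ds$ is tangent to the fibres. The flow $\Upsilon_y$ of $Z+\bar Z$ is thus complete, and it preserves $f$ and $\Omega$. We have
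$$\Upsilon_1^*\omega_1-\omega_1=d(\gamma'+\bar\gamma'),\qquad \gamma'=\int_0^1\Upsilon_y^*(i_Z\omega_1)\,dy,\qquad f_*(\Omega\wedge\gamma')=-2\pi h\,ds.$$
By Serre duality, $\gamma-\gamma'$ is $\dbar$-exact on every smooth fibre. Since $R^1f_*\mathcal O$ is a line bundle and $H^1(U,\mathcal O)=H^0(D,R^1f_*\mathcal O)$, it is $\dbar$-exact on $U$. Take $\Upsilon=\Upsilon_1$.
\end{proof}

Over a disc of regular values, write the fibres as $\mathbf C_y/(\mathbf Z+\varpi(s)\mathbf Z)$ and apply the lemma to a multiple of $dd^c\big((\operatorname{Im}y)^2/\operatorname{Im}\varpi\big)$. We get a closed form $\theta\ge0$, flat on the fibres, such that $\theta^2=0$ and $\omega(t)-\theta$ is $dd^c$-exact for all $t$. Two such forms differ by a form from the base, which vanishes because $\theta^2=0$. So $\theta$ is defined on the union of all smooth fibres. Let $\langle\cdot\rangle$ be the fibrewise mean with respect to $\theta$, and put
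$$\omega_B=\frac1{4\pi}f_*\omega^2\asymp t\alpha,\qquad \omega_{sf}=\theta+\omega_B,\qquad a=\frac{\omega|_{X_s}}{\theta|_{X_s}},\qquad J=\frac{\omega^2}{\omega_{sf}^2}=\frac{e^w}{\langle e^w\rangle}\asymp1.$$
Since $\Omega\wedge\overline\Omega=2\theta\wedge\alpha$, we have
\begin{equation}\label{a}
a=J\tr_\omega\omega_B=te^w\tr_\omega\alpha\le C|s|^{-2}.
\end{equation}
The flat torus $(X_s,\theta)$ has diameter at most $C\sqrt T$ and first eigenvalue at least $c/T$. Its Green function is bounded in absolute value by $C(T+\log^+(1/d))$, where $d$ is the distance. Using (\ref{a}) and $\langle a\rangle=1$, and splitting Green's integral at $d=|s|^2$, we obtain
\begin{equation}\label{green}
-(\omega+\theta)\le dd^c\psi\le\omega+\theta\ \text{ on }X_s\quad\Longrightarrow\quad\osc_{X_s}\psi\le C\log\frac1{|s|}.
\end{equation}

\section{An integral comparison lemma}

Call a real $(1,1)$-form $\xi$ \emph{admissible} if $\xi=dd^c\psi$ over a neighbourhood of each point of the base over which it is defined. Examples are $\Ric$, $\omega-\theta$, and smooth forms from the base. The fibrewise energy
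$$\cD(\xi)(s)=\int_{X_s}i\partial\psi\wedge\dbar\psi=-\int_{X_s}\psi\,\xi$$
depends only on $\xi|_{X_s}$. By the eigenvalue bound,
\begin{equation}\label{poincare}
0\le\cD(\xi)\le CT\int_{X_s}\Big(\frac{\xi|_{X_s}}{\theta|_{X_s}}\Big)^2\theta.
\end{equation}
For a K\"ahler form $\omega'$, let $\lambda_1,\lambda_2$ be the eigenvalues of $\omega$ with respect to $\omega'$, and set
$$Q(\omega')=(\sqrt{\lambda_1}-1)^2+(\sqrt{\lambda_2}-1)^2.$$
Note that $(\sqrt a-1)^2\le Q(\omega_{sf})$, since $a$ lies between the two eigenvalues.

\begin{lemma}\label{compare}
Let $\zeta\in C_c^\infty(D)$ be nonnegative and constant near $0$. If $\xi$ is admissible over a neighbourhood of $\operatorname{supp}\zeta$, then
\begin{equation}\label{identity}
-\int\zeta\,\xi^2=\int_D\cD(\xi)\,dd^c\zeta.
\end{equation}
If $\omega'$ is K\"ahler there, $\omega-\omega'$ is admissible and $\omega'^2\asymp\omega^2$, then
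\begin{equation}\label{Q}
\int\zeta\,Q(\omega')\,\omega^2\le C\int_D\cD(\omega-\omega')\,|dd^c\zeta|+C\int\zeta\Big(\log\frac{\omega^2}{\omega'^2}\Big)^2\omega^2.
\end{equation}
\end{lemma}

\begin{proof}
By a partition of unity on the base we may assume $\xi=dd^c\psi$. Then $\int\zeta\xi^2=\int\psi\,\xi\wedge dd^c\zeta$, which is (\ref{identity}).

Put $x=|\sqrt{\lambda_1}-\sqrt{\lambda_2}|$ and $y=|\sqrt{\lambda_1\lambda_2}-1|$. Comparing $\sqrt{\lambda_i}$ with $(\lambda_1\lambda_2)^{1/4}$ gives $|\sqrt{\lambda_i}-1|\le x+y$. Hence $Q\le4(x^2-y^2)+8y^2$. But
$$(x^2-y^2)\,\omega'^2=-(\lambda_1-1)(\lambda_2-1)\,\omega'^2=-(\omega-\omega')^2,$$
so (\ref{Q}) follows from (\ref{identity}).
\end{proof}

\begin{proposition}\label{sf}
In every chart,
\begin{equation}\label{Qsf}
\int_U\big((w-\langle w\rangle)^2+(\log J)^2\big)\omega^2\le Ct^{-\delta},\qquad\int_{U'}Q(\omega_{sf})\,\omega^2\le C.
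\end{equation}
Moreover, with $H=t^{1/20}$, there are uniformly bounded constants $c_t$ such that
\begin{equation}\label{ct}
\int_{\{\rho\le2H\}}(w-c_t)^2\omega^2\le Ct^{-\delta}.
\end{equation}
\end{proposition}

\begin{proof}
By (\ref{w}) we have $\int_{X_s}i\partial w\wedge\dbar w\le C/t$. Together with (\ref{poincare}) for $\xi=\Ric$ and (\ref{a}), the Poincar\'e inequality gives
$$\int_{X_s}(w-\langle w\rangle)^2\theta\le C\min\Big\{\frac Tt,\ T^2|s|^{-4}\int_{X_s}|\Ric|^2\theta\Big\}.$$
Integrate against $\omega_B$. Use the first bound for $|s|\le t^{-1/10}$, and the second with (\ref{L2}) elsewhere. Since $\langle(\log J)^2\rangle\le C\langle(w-\langle w\rangle)^2\rangle$, this proves the first inequality in (\ref{Qsf}).

By (\ref{green}), $\cD(\omega-\omega_{sf})\le C\log(1/|s|)$. Apply (\ref{Q}) with the product of a fixed cutoff and $\phi(N^{-1}\log(1/|s|))$. The $dd^c$ of the second factor has total mass $O(1/N)$, and $\cD\le CN$ on its support. Letting $N\to\infty$ proves the second inequality.

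The set $\{\rho\le2H\}$ has volume at most $CH^2\log t$. Since $\theta$ is closed and nonnegative, the Cauchy-Schwarz inequality gives
$$2\pi\,i\partial\langle w\rangle\wedge\dbar\langle w\rangle\le f_*(i\partial w\wedge\dbar w\wedge\theta)\le\frac Ctf_*(\omega\wedge\omega_{sf})\le\frac Ctf_*\big((1+Q(\omega_{sf}))\omega^2\big).$$
So the bounded function $\langle w\rangle$ has Dirichlet energy at most $Ct^{-1}H^2\log t$ on the disc $\{\rho\le2H\}$. Rescale this disc to unit size and normalize $\omega_B$ to have mass one on it. By (\ref{alpha}), its density is then bounded in $L^{11/10}$. The H\"older and Sobolev-Poincar\'e inequalities give $\int(\langle w\rangle-c_t)^2\omega_B\le Ct^{-1}H^4\log^2t$, where $c_t$ is the mean of $\langle w\rangle$ on the disc. This proves (\ref{ct}).
\end{proof}

\section{Model metrics near fibres with infinite monodromy}

We will need an integral error of size $\ell^4$, the volume of one ball of radius $\ell$. For finite monodromy this is (\ref{Qsf}). In this section $U$ has infinite monodromy, and we construct a better model.

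Let $U_n$ be the surface of type $I_n$ whose fibre over $z\neq0$ is $\mathbf C^*/(p\sim z^np)$. The $N$th component of its central fibre has the coordinate $pz^N$, and $(pz^{N+1},1/(pz^N))$ are coordinates at the node joining it to the next one. For type $I_b$ we have $U=U_n$ with $n=b$ and $s=z$. For type $I_b^*$ we have $n=2b$ and $s=z^2$, and $U$ is the minimal resolution of the quotient of $U_n$ by $\iota(z,p)=(-z,1/p)$. In both cases we take $\Omega=dz\wedge dp/p$. Put $\Lambda=te^{c_t}$.

\begin{proposition}\label{model}
There are a K\"ahler form $\hat\omega$ and a smooth function $\hat F$ on $U$, depending on $t$, such that $\omega-\hat\omega$ is admissible and the following hold.
\begin{enumerate}
\item[(a)] The metrics $\ell^{-2}\hat\omega$ have bounded geometry on $U'$. Their pointed limits as $t\to\infty$ contain no rational curves, and one of these limits is the Taub-NUT metric on $\mathbf R^4$.
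\item[(b)] We have $\hat\omega^2\asymp\Lambda\,\Omega\wedge\overline\Omega$, $|dd^c\hat F|_{\hat\omega}\le C$ and
$$\int_U\Big(\Big(\log\frac{\hat\omega^2}{\Lambda\,\Omega\wedge\overline\Omega}\Big)^2+(\tr_{\hat\omega}dd^c\hat F-1)^2\Big)\hat\omega^2\le C\ell^4.$$
\item[(c)] Where $\rho\ge C$, the integrand in (b) vanishes and $|dd^c\hat F-\Lambda\alpha|_{\hat\omega}\le Ce^{-c\rho}$.
\end{enumerate}
\end{proposition}

Properties (a)--(c) are preserved by the automorphisms in Lemma \ref{translate}, and $U$ retracts onto $X_0$. So, in place of admissibility, it suffices to arrange that $\hat\omega$ and $\omega$ give the same area to each component of $X_0$. These areas are independent of $t$. In this section $|E|$ denotes the $\omega$-area of a component $E$ divided by $2\pi$.

\subsection{The Gibbons-Hawking ansatz and fibres of type $I_b$}

Put
$$\sigma=\sqrt{2\Lambda}\,z,\qquad A=n\log(2\Lambda)\asymp\ell^{-2},\qquad\tau=-n\log|z|^2=A-n\log|\sigma|^2.$$
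Then $|\sigma|\asymp\rho$. Let $h$ be a piecewise linear function on $\mathbf R$ with integer slopes, such that $h_0=h-nx^2/2$ has period one and mean zero. Write $h''=\sum e_i\delta_{x_i}$, and call $e_i$ the charge at $x_i$. Let $r_i$ be the distance to $(0,x_i)$ in $\mathbf R^3=\{(\sigma,x)\}$. Let $G$ be the Green function of period one in $x$, with poles $1/r$ at the integers and with $G=-\log|\sigma|^2+O(e^{-|\sigma|})$ at infinity. Define
$$K=\frac\tau2x^2-\frac{|\sigma|^2}4(\tau+2n)+G*h_0,\qquad V=K_{xx},\qquad F=\frac{|\sigma|^2}4(\tau+2n)-\frac12|\sigma|\partial_{|\sigma|}(G*h_0),$$
where the convolution is over $x\in\mathbf R/\mathbf Z$. Thus $F=-\Lambda\partial_\Lambda K$ at fixed $(z,x)$.

The function $K$ is harmonic off the axis $\sigma=0$, and $K+h\log|\sigma|^2$ is locally bounded. By removal of singularities, near $(0,x_i)$ we have
\begin{equation}\label{K}
K=A\Big(\frac{x^2}2-\frac{|\sigma|^2}4\Big)+e_i\Big((x-x_i)\operatorname{arsinh}\frac{x-x_i}{|\sigma|}-r_i\Big)-\Big(h-\frac{e_i}2|x-x_i|\Big)\log|\sigma|^2+K_i,
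\end{equation}
where $K_i$ is smooth and independent of $\Lambda$. The same holds at the other points of the axis with $e_i=0$. Thus, locally and up to smooth functions independent of $\Lambda$,
\begin{equation}\label{VF}
V=A+\frac{e_i}{r_i},\qquad F=\frac A4|\sigma|^2+\frac{e_i}2r_i.
\end{equation}
For $|\sigma|\ge1$, the function $G*h_0$ and its derivatives are $O(e^{-|\sigma|})$, and $V=\tau+O(e^{-|\sigma|})$.

We also use the rescaled variables $\sigma'=A\sigma$, $x'=Ax$ and $r_i'=Ar_i$. Discard the ball $\{r_i'<r_0\}$ about each negative charge, where $r_0$ is large and fixed. Then $V>0$. Perform the Legendre transform
$$\log|p|^2=K_x,\qquad\Phi=xK_x-K.$$
With $\vartheta=dp/p-K_{x\sigma}d\sigma$, the equation $4K_{\sigma\bar\sigma}=-V$ gives
\begin{equation}\label{GH}
\omega_{GH}:=dd^c\Phi=\frac V4\,i\,d\sigma\wedge d\bar\sigma+\frac1V\,i\,\vartheta\wedge\bar\vartheta,\qquad\omega_{GH}^2=\Lambda\,\Omega\wedge\overline\Omega.
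\end{equation}
The shift $x\mapsto x+1$ adds $\tau$ to $\log|p|^2$ and a pluriharmonic function to $\Phi$. So $\omega_{GH}$ and $F$ are invariant under $p\mapsto z^np$. At fixed $(z,p)$ we have $F=\Lambda\partial_\Lambda\Phi$, and differentiating (\ref{GH}) gives $\tr_{\omega_{GH}}dd^cF=1$.

Over an interval of the axis on which $h=Nx+c$, formula (\ref{K}) shows that
\begin{equation}\label{poles}
\log|p\sigma^N|^2\quad\text{and}\quad\Phi-c\log|\sigma|^2\quad\text{are smooth in }(\sigma,x).
\end{equation}
So $\omega_{GH}$ extends across the curve $\sigma=0$ with coordinate $p\sigma^N$, and its area form on this curve is $dx\wedge d\arg p$. At a charge $e_i=1$, the two coordinates at the node have squared moduli $r_i\pm(x-x_i)$, up to smooth positive factors. This is the usual smooth completion of a Gibbons-Hawking metric at a unit charge (see \cite{Le} and \cite[\S3]{GW}). The functions $\sigma,x,r_i$, and hence $F$, are smooth on it.

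The Riemannian metric of $A\omega_{GH}$ is
\begin{equation}\label{riem}
\frac{V}{2A}\big(|d\sigma'|^2+dx'^2\big)+\frac{2A}V(\operatorname{Im}\vartheta)^2.
\end{equation}
Near a unit charge we have $V/A\to1+1/r_i'$. So (\ref{riem}) converges smoothly to Taub-NUT, and $AF$ converges smoothly up to additive constants. Along a sequence of points with $\min r_i'\to\infty$, the limit is flat. It does not collapse, because the orbits of $\arg p$ have length $\asymp\sqrt{A/V}\ge c$ and a period of $x$ has length $\asymp\sqrt{AV}\to\infty$. Neither limit contains a rational curve.

Where $\min r_i'\ge1$, formula (\ref{VF}) and the expansions for $|\sigma|\ge1$ give
$$|dd^cF|_{\omega_{GH}}\le C\big(V^{-1}|\partial^2F|+V^{-2}|\partial V||\partial F|\big)\le C,$$
with Euclidean derivatives in $(\sigma,x)$. Finally, $dd^c\big(|\sigma|^2(\tau+2n)/4\big)=(\tau/4)\,i\,d\sigma\wedge d\bar\sigma=\Lambda\alpha$, which gives the estimate in (c).

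For type $I_b$, place $b$ unit charges in each period, separated by the numbers $|E|$ of the consecutive components. Translating all the charges adds an arbitrary constant to the slopes of $h$. So we can make the slope equal to $N$ on the interval assigned to the $N$th component. Then $\hat\omega=\omega_{GH}$ and $\hat F=F$ prove Proposition \ref{model}, and the integrand in (b) vanishes identically.

\subsection{Fibres of type $I_b^*$}

Now $X_0=E_1+E_2+2(C_0+\dots+C_b)+E_1'+E_2'$. The curve $C_N$ comes from the $N$th component of $U_n$, and $E_1,E_2$ lie over the fixed points $(z,p)=(0,1),(0,-1)$. The other end has the same description in terms of $i^bz^bp$ and $x-1/2$. We treat both ends in the same way and describe only the first.

Since $\Phi$ and $F$ depend on $p$ only through $|p|$, we may change the sign of $p$ at each end separately. So assume
$$|E_1|=y_2-y_1,\qquad|E_2|=y_2+y_1,\qquad0\le y_1<y_2,$$
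and similarly at the other end. Take $h$ even, with slopes $-2,-1,0,\dots,b,b+1,b+2$ on consecutive subintervals of $[0,1/2]$ of lengths
$$y_1,\ |E_1|,\ |C_0|,\ \dots,\ |C_b|,\ |E_1'|,\ y_1'.$$
These lengths add up to $1/2$ because the fibre has area $2\pi$. All charges outside $\frac12\mathbf Z$ equal $1$. The charge at $0$ is $-2k$, where $k=2$ if $y_1>0$ and $k=1$ if $y_1=0$. The functions $\Phi$ and $F$ are $\iota$-invariant.

Fix $x_*$ in the interior of the interval of slope $0$. We keep $\omega_{GH}$ and $F$ outside the region $\{|\sigma'|\le C,\ |\log|p|^2|\le Ax_*+3\}$ and its analogue at the other end. We regard this region as a subset of the minimal resolution $Y$ of $(\mathbf C_{\sigma'}\times\mathbf C_p^*)/\iota$, which does not depend on $t$. Put
$$\Phi'=A(\Phi-h(0)\log|\sigma|^2)+\text{const},\qquad F'=AF+\text{const},$$
and let $r'$ be the rescaled distance to the origin. The smooth term in (\ref{K}) has no linear part at the origin, by symmetry. So for suitable constants, as $t\to\infty$,
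\begin{equation}\label{limit}
\Phi'\to\frac{x'^2}2+\frac{|\sigma'|^2}4-2kr',\qquad F'\to\frac{|\sigma'|^2}4-kr',\qquad\log|p|^2\to x'-2k\operatorname{arsinh}\frac{x'}{|\sigma'|}.
\end{equation}

\medskip\noindent{\bf Step 1. Coordinates near the axis.}
The part $\{|\sigma'|\le4,\ r_0\le x'\le Ax_*+C\}$ of the Gibbons-Hawking space lies in a toric surface $Y_1$. This surface has the chart $(p,\sigma'/p)$ and, if $k=2$, the second chart $(p/\sigma',\sigma'^2/p)$. By (\ref{poles}) and (\ref{limit}), $|p/\sigma'^k|$ is uniformly bounded on the face $x'=r_0$. Thus, for a large fixed $r_1$, the Gibbons-Hawking space contains the subset of $Y_1$ where $|\sigma'|\le4$, $|p/\sigma'^k|\ge r_1$ and $\log|p|^2\le Ax_*+3$.

Consider the $\iota$-invariant functions
$$P=\sigma'\,\frac{p-1}{p+1},\qquad q=\frac{(p-1)^2}p,\qquad\nu=\frac q{P^k}.$$
They satisfy
\begin{equation}\label{Pq}
dP\wedge\frac{dq}q=d\sigma'\wedge\frac{dp}p,\qquad\sigma'^2=P^2+\frac{4P^2}q,\qquad\frac qP=\frac{p-1/p}{\sigma'},\qquad\frac q{P^2}=\frac{(p+1)^2}{p\sigma'^2}.
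\end{equation}
The surface $Y$ is the quotient of the blow-up of $\mathbf C\times\mathbf C^*$ at $(0,\pm1)$. Hence $q/P$ and $q/P^2$ are holomorphic maps $Y\to\mathbf{CP}^1$, with polar sets $C_0$ and $C_0\cup E_1$ respectively. It follows that substituting $(P,q)$ for $(\sigma',p)$ defines a holomorphic map $\{\nu\ne0\}\to Y_1$. This map is generically injective and preserves nowhere vanishing $2$-forms, so it is an open embedding. By (\ref{Pq}), $|P|<4$ where $|\sigma'|\le3$ and $|\nu|\ge r_1$.

Put $Y^\circ=\{\nu\neq\infty\}$. A bound on $|\sigma'|+|\nu|$ bounds $p+1/p$, so $|\sigma'|+|\nu|$ is proper on $Y^\circ$. In particular $\mathcal K=\{|\sigma'|\le r_0,\ |\nu|\le r_1\}$ is compact.

\medskip\noindent{\bf Step 2. Gluing.}
Take $r_1$ large compared with $r_0$. Outside $\mathcal K$ define
$$\Psi=\zeta\,\Phi'(P,q)+(1-\zeta)\,\Phi'(\sigma',p),\qquad\zeta=\phi(|\sigma'|)\,\phi(\log|q|^2-Ax_*).$$
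The second term is defined wherever it is needed: if $1\le|\sigma'|\le r_0$ and $|\nu|\ge r_1$, then $|p|$ or $1/|p|$ is large, which corresponds to $|x'|\ge r_0$. We glue $F'$ in the same way.

On $\operatorname{supp}d\zeta$ choose the lift with $|p|>1$. There, either $1\le|\sigma'|\le2$ or $x=x_*+o(1)$. In both cases $|p|\ge e^{cx'}$, and $P/\sigma'$ and $q/p$ are $1+O(1/|p|)$. By (\ref{K}), in the coordinates $(\sigma',\log p)$, each derivative of $\Phi'$, of $F'$, and of the metric and its inverse is bounded by a power of $x'$. Here we use that $A\le Cx'$ once $x$ is bounded away from $0$. The only exception is a term $O(A)\log|\sigma'|^2$ of $\Phi'$ near $C_0$, and it contributes the smooth function $O(A)\log|P/\sigma'|^2$ to the difference of the two potentials.

Hence the two potentials differ by $O(e^{-cx'})$ with all derivatives, and so do the two versions of $F'$. For large $r_1$, the form $dd^c\Psi$ therefore extends across the central fibre to a K\"ahler form outside $\mathcal K$. It differs from a rescaled Gibbons-Hawking form by $O(e^{-cx'})$, and only in the tube $|\sigma'|\le2$.

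\medskip\noindent{\bf Step 3. Filling in $\mathcal K$.}
On the first three intervals of the positive axis, $h-h(0)$ equals $-2x$, $-x-y_1$ and $-y_1-y_2$. By (\ref{poles}), the only singularities of $\Psi/A$ are logarithmic poles along $E_1$ and $C_0$, with coefficients $-y_1$ and $-y_1-y_2$. Thus $\Psi$ is smooth on $Y^\circ\setminus\mathcal K$. By (\ref{limit}) it converges there, locally smoothly, to a strictly plurisubharmonic function $\Psi_\infty$ which tends to $+\infty$ at infinity in $Y^\circ$.

The functions $g_1=\sigma'^2$, $g_2=p+1/p$ and $g_3=q/P$ define an immersion of $Y^\circ$. Indeed, $dg_1\wedge dg_3$ and $dg_2\wedge dg_3$ are $2g_2$ and $g_3^2$ times $d\sigma'\wedge dp/p$, and $g_2^2-g_1g_3^2=4$. Fix $m_0$ so large that $\Psi_\infty<m_0-2$ near $\partial\mathcal K$. On the compact set $\mathcal K\cup\{\Psi_\infty\le m_0+4\}$ replace $\Psi$ by
$$\widetilde{\max}(\Psi,m_0)+\epsilon\,\phi(\Psi_\infty-m_0-1)\sum|g_i|^2.$$
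Here $\widetilde{\max}$ is a regularized maximum, equal to the maximum when its arguments differ by at least $1$, and on $\mathcal K$ the expression means $m_0+\epsilon\sum|g_i|^2$. For a small fixed $\epsilon$ the new $\Psi$ is strictly plurisubharmonic, uniformly in $t$. We also cut off the glued $F'$ so that it vanishes near $\mathcal K$. Undoing the rescaling gives $\hat\omega$ and $\hat F$ on all of $U$.

\medskip\noindent{\bf Step 4. Conclusion.}
The only new pointed limit is a complete K\"ahler metric on $Y^\circ$. This surface carries a strictly plurisubharmonic function, so it contains no compact curve. This proves (a). In the metric $A\hat\omega$, the integrand in (b) is bounded on a fixed compact set, is $O(e^{-cx'})$ on a tube of bounded cross-section, and vanishes elsewhere. So its integral against $\hat\omega^2$ is $O(A^{-2})$. The remaining assertions of (b) and (c) are inherited from $\omega_{GH}$.

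Near $E_1\cup E_2$ the Poincar\'e-Lelong formula gives
$$\hat\omega=A^{-1}dd^c\Psi+2\pi\big(y_1[E_1]+(y_1+y_2)[C_0]\big).$$
So $E_1$ and $E_2$ have $\hat\omega$-areas $2\pi(y_2-y_1)$ and $2\pi(y_2+y_1)$. The area of $C_N$ is $2\pi$ times the length of the interval of slope $N$; by Stokes' theorem, the gluing near $x=x_*$ does not change it. This completes the proof of Proposition \ref{model}. \qed

\subsection{Comparison with the flow}

Put $\gamma=(1-\phi(\rho/H))(\omega_B-\Lambda\alpha)$ and $\omega'=\hat\omega+\gamma$. In a chart with finite monodromy we put $\omega'=\omega_{sf}$ instead.

\begin{proposition}\label{close}
In a chart with infinite monodromy, $\omega'\asymp\hat\omega$. In every chart, $\omega'^2\asymp\omega^2$ and
\begin{equation}\label{Ql}
\int_{U'}Q(\omega')\,\omega^2\le C\ell^4.
\end{equation}
\end{proposition}

\begin{proof}
By Proposition \ref{sf} we may assume that the monodromy is infinite. On $\{\rho\ge H\}$, property (c) gives
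$$\hat\omega|_{X_s}/\theta|_{X_s}=\tr_{\hat\omega}(\Lambda\alpha)=1+O(e^{-cH}).$$
Since $-(1-c)\Lambda\alpha\le\gamma\le C\Lambda\alpha$, it follows that $\omega'\asymp\hat\omega$. It also follows that $\omega'^2=(1+O(e^{-cH}))\,2\theta\wedge(\Lambda\alpha+\gamma)$ on this set. The form $2\theta\wedge(\Lambda\alpha+\gamma)$ lies between $\Lambda\,\Omega\wedge\overline\Omega$ and $\omega_{sf}^2$, and it equals the latter for $\rho\ge2H$. Hence (b), (\ref{Qsf}) and (\ref{ct}) bound the last term of (\ref{Q}) by $C\ell^4+Ct^{-\delta}$.

Take a fixed cutoff $\zeta$ in (\ref{Q}). On the support of $dd^c\zeta$, both $a$ and $T$ are bounded and $\omega_B\asymp t\,i\,ds\wedge d\bar s$. There (\ref{poincare}) gives $\cD(\omega-\omega')\le C\int_{X_s}Q(\omega_{sf})\theta+Ce^{-cH}$. So the other term of (\ref{Q}) is at most $C/t$, by (\ref{Qsf}).
\end{proof}

\section{Estimates}

\subsection{Volume non-collapsing}

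\begin{lemma}\label{noncollapse}
For $x\in U'$ and $0<r\le\ell$ we have $|B(x,r)|\ge cr^4$.
\end{lemma}

\begin{proof}
Rescale $\omega$ and $\omega'$ by $\ell^{-2}$, so that $\int_{U'}Q\le C$, where $Q=Q(\omega')$. Let $W=U'$ if the monodromy is infinite, and $W=U'\cap\{\rho\ge1\}$ otherwise. Then $|U'\setminus W|\le C$. Every point of $W$ has a neighbourhood on which $\omega'$ is uniformly bi-Lipschitz to the Euclidean unit ball. In the first case this follows from Proposition \ref{model}(a). In the second it follows from (\ref{alpha}), because in real lattice coordinates $\omega_{sf}$ is the orthogonal sum of $\omega_B$ and flat tori from a compact family.

Choose such balls $B_i$, with bounded overlap, whose concentric halves cover $W$. Call two of them adjacent if their halves meet. Put
$$I_i(x)=\int_{B_i}\sqrt{Q(y)}\,|x-y|^{-3}dy,\qquad\mathcal G_i=\{x\in B_i:I_i(x)\le N\},\qquad\mathcal G=\bigcup\mathcal G_i.$$
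By Young's inequality, $\int_{B_i}I_i^2\le C\int_{B_i}Q$. So for a large fixed $N$ we have $|\mathcal G_i|\ge c$ and $|U'\setminus\mathcal G|\le C$.

Let $x\in\mathcal G$ and $g=d_\omega(x,\cdot)$. Then $|dg|_{\omega'}\le C(1+\sqrt Q)$. By the Riesz potential estimate, $g$ differs on $\mathcal G_i$ from its mean over $B_i$ by at most $C$. By the Poincar\'e inequality, its means over adjacent balls differ by at most $C$. The adjacency graph is connected, and its size tends to infinity with $t$. So for each fixed $r$ and all large $t$, the ball $B(x,r)$ contains at least $cr-C$ of the sets $\mathcal G_i$. Thus $|B(x,r)|\ge cr-C$, with constants independent of $r$.

Let $U''\subset U'$ be the part over a smaller disc. Suppose that some point of $U''$ has distance more than $r$ from $\mathcal G$. Since $U''$ is connected and meets $\mathcal G$, there is $y\in U''$ with $d(y,\mathcal G)=r$. Then $B(y,r)\subset U'\setminus\mathcal G$, and (\ref{BG}) gives
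$$cr-C\le|B(y,3r)|\le C|B(y,r)|\le C.$$
This is false for a large fixed $r$. Therefore $|B(y,C)|\ge1$ for every $y\in U''$, and the lemma follows from (\ref{BG}).
\end{proof}

\subsection{The curvature estimate}

\begin{proposition}\label{curv}
On $U'$ we have $|\Rm|\le C\ell^{-2}$.
\end{proposition}

\begin{proof}
Let $\zeta:\Sigma\to[0,1]$ be any smooth function equal to $1$ near the poles of $j$, and put $\ell_*^{-2}=1+\zeta\log t$. It suffices to bound $\ell_*^2|\Rm|$ on $X$. By Lemma \ref{noncollapse}, the flow is non-collapsed at all scales below $\ell_*$.

Suppose that there is no such bound. Choose $(x_i,t_i)$ where $\ell_*^2|\Rm|$ attains its maximum over all times up to $t_i$, with these maxima tending to infinity. We may assume that the $x_i$ lie in one $U'$. The function $\ell_*^{-2}$ is non-decreasing in $t$, and its gradient is $O(t^{-1/2}\log t)$. So $|\Rm|\le2|\Rm|(x_i,t_i)$ on $B_{t_i}(x_i,1)$ at all earlier times.

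Rescale by $|\Rm|(x_i,t_i)$. By Hamilton's compactness theorem, a subsequence converges to a complete non-flat ancient flow on a K\"ahler surface $M$ with Euclidean volume growth. It is scalar-flat by Theorem \ref{ST}, hence Ricci-flat. Its curvature is in $L^2$ by (\ref{L2}). By (\ref{w}), multiples of $\Omega$ converge to a holomorphic $2$-form of constant length, so $M$ is hyperk\"ahler. Such a space is ALE \cite{BKN}, and it is diffeomorphic to the minimal resolution of $\mathbf C^2/\Gamma$ for a nontrivial finite group $\Gamma\subset SU(2)$ \cite{Kr}. In particular, it contains a sphere of self-intersection $-2$. Transplanting this sphere to $U$, we obtain classes $S_i\in H_2(U,\mathbf Z)$ with
$$S_i^2=-2,\qquad\int_{S_i}\omega(t_i)\to0.$$

The group $H_2(U,\mathbf Z)$ is freely generated by the components of $X_0$. The intersection form is even, and it is negative definite on the span of any proper subset of the components. Write $S_i=S_+-S_-$, with $S_\pm$ effective and without common components. If both were nonzero, then $S_i^2\le S_+^2+S_-^2\le-4$. So $S_i$ or $-S_i$ is effective. The areas of the components are positive and independent of $t$, which gives a contradiction.
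\end{proof}

By Shi's estimates, $\ell^{-2}\omega$ now has bounded geometry on $U'$. In particular, it has holomorphic coordinate balls of a definite size on which it is uniformly Euclidean.

\begin{corollary}\label{equiv}
If the monodromy is infinite, then $\omega\asymp\hat\omega$ on $U'$. In every chart there is $\rho_0\ge1$ such that $a\asymp\tr_\omega\omega_B\le C$ on $U'\cap\{\rho\ge\rho_0\}$.
\end{corollary}

\begin{proof}
Consider a sequence of holomorphic maps of bounded energy from the unit ball of $\mathbf C^2$ to K\"ahler manifolds of bounded geometry, whose pointed limits contain no rational curves. We claim that their derivatives at $0$ are bounded. The energy is a constant multiple of the average area of the restrictions to complex lines through $0$. So if the claim fails, there are discs of bounded area whose derivatives at $0$ are unbounded. Brody's reparametrization gives a nonconstant entire curve of finite area in a pointed limit. By removal of singularities it extends to a rational curve, a contradiction.

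For infinite monodromy, apply the claim to the identity map from the coordinate balls of $\ell^{-2}\omega$ to $(U,\ell^{-2}\hat\omega)$. The energy is bounded by (\ref{Ql}), since $\tr_\omega\omega'\le C(1+Q(\omega'))$. Thus $\hat\omega\le C\omega$. The volume forms are comparable, so $\omega\asymp\hat\omega$. The bound on $a$ follows from Proposition \ref{model}(c).

For finite monodromy, apply the claim to the map $y=t^{1/(2\beta)}s$ into $\big(\mathbf C,(1+|y|^2)^{\beta-1}|dy|^2\big)$. The pullback of this metric is at most $C\omega_B\le C\omega'$, and it is comparable to $\omega_B$ for $\rho\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, part 2]
For the unnormalized flow, the three rates are $1/t$, $1$ and $\log t$. In the first case, the upper bound is \cite[Theorem 1.6]{ToZ}, and the lower bound holds because the mean of $R$ is asymptotic to $-1/t$. In the other cases the upper bound is Proposition \ref{curv}.

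In the second case some fibre contains a rational curve, whose area is constant. As in \cite{ToZ}, the Gauss equation and the Gauss-Bonnet formula on its normalization give $\sup|\Rm|\ge c$.

In the third case $j$ has a pole. Suppose that $\sup|\Rm|/\log t\to0$ along a sequence of times. By Corollary \ref{equiv} and Proposition \ref{model}(a), some pointed limit of $\ell^{-2}\omega$ is a complete flat manifold bi-Lipschitz to Taub-NUT. It is simply connected and has cubic volume growth, which is impossible.
\end{proof}

We record an upper bound for distances. Let $d_B$ be the distance defined by $\omega_B$.

\begin{lemma}\label{dist}
For regular values $s,s'$ we have $d(X_s,X_{s'})\le d_B(s,s')$. Every fibre in $U'$ has diameter at most $C/\ell$ in $(U,\omega)$. Consequently $\{\rho\le r\}\cap U'$ has diameter at most $Cr/\ell$ for $r\ge1$.
\end{lemma}

\begin{proof}
Since $\omega$ is closed, parallel transport orthogonal to the fibres preserves the measures $\omega|_{X_s}=a\theta$. The horizontal lift of an $\omega_B$-unit vector has squared length $J/a$, whose mean for this measure is $\langle J\rangle=1$. So the mean length of the horizontal lifts of a path is at most its $\omega_B$-length. This proves the first statement.

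By the monotonicity formula, a fibre has area at least $c\ell^2$ in each ball of radius $\ell$ centred on it. It is connected and has area $2\pi$, which gives the second statement. The third follows from these two and (\ref{alpha}).
\end{proof}

\subsection{The Ricci curvature estimate}

We first construct a model for the form $\Ric/R$.

\begin{lemma}\label{eta}
There is a smooth admissible form $\eta$ on $U'$ with $|\eta|\le C$ and $\int_{U'}(\tr_\omega\eta-1)^2\omega^2\le C\ell^4$.
\end{lemma}

\begin{proof}
For finite monodromy take $\eta=(1-\phi(\rho/\rho_0))\omega_B$. It is bounded by Corollary \ref{equiv}. The set $\{\rho\le2\rho_0\}$ has bounded volume. Outside it, $\tr_\omega\eta=a/J$ is bounded, and so $(a/J-1)^2\le CQ(\omega_{sf})$.

For infinite monodromy take $\eta=dd^c\hat F+\gamma$. Since $\omega\asymp\omega'\asymp\hat\omega$, we have $|\eta|\le C$ and $|\tr_\omega\eta-\tr_{\omega'}\eta|^2\le CQ(\omega')$. Moreover,
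$$(\tr_{\omega'}\eta-1)\,\omega'^2=(\tr_{\hat\omega}dd^c\hat F-1)\,\hat\omega^2+2\gamma\wedge(dd^c\hat F-\Lambda\alpha).$$
Now apply (\ref{Ql}) and Proposition \ref{model}(b),(c).
\end{proof}

\begin{theorem}\label{ricci}
On $X$ we have $|\Ric|\le C/t$ and $|\nabla R|\le Ct^{-3/2}$.
\end{theorem}

\begin{proof}
Suppose that $t|\Ric|\le M$ at all times up to $t_0$, where $M\ge1$. If $g$ solves the heat equation from time $t'$, then $(t-t')|\nabla g|^2+g^2$ is a subsolution. Hence $|\nabla g|\le(t-t')^{-1/2}\sup|g(t')|$. Apply this and Duhamel's formula to $(\partial_t-\Delta)R=|\Ric|^2$, on a time interval of length $\tau=t/(2M^2)$. For $t\le t_0$ we obtain
\begin{equation}\label{gradR}
|\nabla R|\le C\big(\tau^{-1/2}t^{-1}+\tau^{1/2}M^2t^{-2}\big)\le CMt^{-3/2}.
\end{equation}
So it suffices to bound $M$ when $t_0$ is large and $t_0|\Ric|(x_0,t_0)=M$ for some $x_0\in U'$.

Fix $t\in[t_0-1,t_0]$, and give $D$ the flat cone metric $t|s|^{2\beta-2}|ds|^2\asymp\omega_B/T$. Choose cutoffs $\zeta_1,\zeta_2$ supported in the ball of radius $CH$ about $f(x_0)$, such that $\zeta_1=1$ on the ball of radius $H$ and $\zeta_2=1$ on $\operatorname{supp}\zeta_1$. We require that both are constant on $\{\rho\le H\}$, and that
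$$|dd^c\zeta_i|\le CH^{-2}T^{-1}\omega_B.$$
Functions of $\rho$ will do if $\rho(x_0)\le100H$, and functions of the distance to $f(x_0)$ will do otherwise. By Corollary \ref{equiv}, $\zeta_1=1$ on $B(x_0,\ell)$. The set $W=f^{-1}(\operatorname{supp}\zeta_2)$ has volume at most $CH^2\log t$. By Lemma \ref{dist}, its diameter is at most $CH\sqrt{\log t}$.

Consider the admissible form $\xi=\Ric-R(x_0,t)\,\eta$. By Theorem \ref{ST}, (\ref{gradR}) and Lemma \ref{eta},
$$\int_W(\tr_\omega\xi)^2\omega^2\le\frac C{t^2}\Big(\ell^4+\frac{M^2H^4\log^2t}t\Big),\qquad\int_W|\xi|^2\omega^2\le\frac C{t^2}M^2H^2\log t.$$
Since $a\le C$ on the support of $dd^c\zeta_i$, formulas (\ref{square}), (\ref{identity}) and (\ref{poincare}) give
$$\int\zeta_i|\xi|^2\omega^2\le\int_W(\tr_\omega\xi)^2\omega^2+CH^{-2}\int_{f^{-1}(\operatorname{supp}\zeta_i)}|\xi|^2\omega^2.$$
Use this for $i=1$ and then for $i=2$, and recall that $H=t^{1/20}$. We find
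$$\int_{B(x_0,\ell)}|\Ric|^2\omega^2\le Ct^{-2}\big(\ell^4+M^2t^{-\delta}\big)\qquad\text{for }t\in[t_0-1,t_0].$$

By Proposition \ref{curv}, $(\partial_t-\Delta)|\Ric|^2\le C\ell^{-2}|\Ric|^2$, and the flow has bounded geometry at scale $\ell$. The parabolic mean value inequality at this scale gives $M^2\le C+CM^2t_0^{-\delta}\log^2t_0$. Hence $M\le C$ when $t_0$ is large.
\end{proof}

\section{Convergence}

Fix finitely many charts whose sets $U'$ cover $X$, and let $\Sigma^\circ$ be the complement of their centres. Put $L=1$ if $j$ is constant and $L=\sqrt{\log t}$ otherwise. By Lemma \ref{dist},
\begin{equation}\label{upper}
d(x,y)\le d_B(f(x),f(y))+CL\le C\sqrt t.
\end{equation}

\subsection{The volume form and the scalar curvature}

The limit metric of \cite{ST1} is $\omega_\infty=\chi+dd^c\varphi_\infty$, where $\varphi_\infty$ is a bounded function on $\Sigma$, smooth at the regular values, with $2\theta\wedge\omega_\infty=e^{\varphi_\infty}\mu$. In particular $\omega_\infty\asymp\alpha$ in each chart. The bounded function $v=u-\varphi_\infty$ satisfies, over $\Sigma^\circ$,
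\begin{equation}\label{v}
\partial_t\omega=\omega_\infty+dd^cv,\qquad\partial_tv=-R-\frac1t,\qquad\omega_B=\langle e^v\rangle\,t\omega_\infty,\qquad\tr_\omega(t\omega_\infty)=ae^{-v}.
\end{equation}

\begin{proposition}\label{rate}
We have $|tR+1|\le Ct^{-1/6}$ on $X$, and $|v|\le Ct^{-1/2}$ outside the sets $\{\rho\le1\}$.
\end{proposition}

\begin{proof}
Let $\Xi\ge1$ be a smooth function on $\Sigma^\circ$ equal to $\log(1/|s|)$ near each centre. Then $|dd^c\Xi|\le C\omega_\infty$. By Theorem \ref{ricci} and (\ref{green}),
\begin{equation}\label{oscv}
\osc_{X_s}v\le C\Xi/t.
\end{equation}
Fix a time $t_1$ and put $\psi(s,t)=\frac1{2\pi}\int_{t_1}^t\big(\int_{X_s}v\,\omega\big)dt'$. Since $\partial_t\omega_B=\frac1{2\pi}f_*(\partial_t\omega\wedge\omega)=\omega_\infty+dd^c\partial_t\psi$, we obtain from (\ref{v}) and (\ref{oscv}) that
$$\partial_t\psi=\log\frac{\omega_B}{t\omega_\infty}+O\Big(\frac\Xi t\Big),\qquad\omega_B=(t+O(1))\,\omega_\infty+dd^c\psi.$$
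For a large $C_1$, consider the functions $\pm\psi-C_1\Xi\log t$. At each time they attain their maxima in $\Sigma^\circ$. At a maximum point their time derivative is at most $Ct^{-1}\log t$, for large $t$. Hence $|\psi|\le C(\log^2t+\Xi\log t)$. By (\ref{oscv}), the same bound holds for $\Theta(x,t)=\int_{t_1}^tv(x,t')\,dt'$.

Next we show that $R$ is H\"older continuous in time. By Theorem \ref{ricci}, (\ref{upper}) and Laplacian comparison, $(\partial_t-\Delta)d(x,\cdot)^2\ge-C$ in the barrier sense. At time $t$ we have $|R-R(x,t)|\le Ct^{-3/2}(\epsilon+d(x,\cdot)^2/\epsilon)$ for every $\epsilon>0$. Also $|(\partial_t-\Delta)R|\le Ct^{-2}$. The maximum principle with $\epsilon=\sqrt\tau$ gives
$$|R(x,t')-R(x,t)|\le C\sqrt\tau\,t^{-3/2}\qquad\text{for }t\le t'\le t+\tau\le2t.$$

Let $x$ lie outside the sets $\{\rho\le1\}$ at time $t$, so that $\Xi\le C\log t$ at $x$. Take $\tau=t^{3/5}$. On $[t,t+\tau]$, the function $\Theta(x,\cdot)$ is $O(\log^2t)$, and it differs from its second order Taylor polynomial at $t$ by $O(\tau^{5/2}t^{-3/2})=O(1)$. So the coefficients of this polynomial satisfy
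$$\tau|v(x,t)|+\tau^2|R(x,t)+1/t|\le C\log^2t.$$
This gives both estimates at $x$. The estimate for $R$ extends to the sets $\{\rho\le1\}$, because they have diameter at most $CL$ and $|\nabla(tR)|\le Ct^{-1/2}$.
\end{proof}

Theorem \ref{ricci} and Proposition \ref{rate} prove part 1 of Theorem \ref{main}.

\subsection{The Gromov-Hausdorff distance}

\begin{lemma}\label{schwarz}
There is $\rho_1$ such that $\tr_\omega(t\omega_\infty)\le1+C\rho^{-2}+Ct^{-1/2}$ on $U'\cap\{\rho\ge\rho_1\}$.
\end{lemma}

\begin{proof}
Let $r=\rho(x)$ be large. By (\ref{oscv}), $\int_U(\log J)^2\omega^2\le C/t$. Apply (\ref{Q}) to $\omega_{sf}$ with cutoffs which are functions of $\rho/r$, supported where $\rho\asymp r$. On these annuli $|dd^c\zeta|\le Cr^{-2}T^{-1}\omega_B$, and $\cD(\omega-\omega_{sf})\le CT\int_{X_s}Q(\omega_{sf})\theta$ because $a\le C$. Two nested applications and (\ref{Qsf}) give
$$\int_{\{r/2\le\rho\le2r\}}Q(\omega_{sf})\,\omega^2\le C(r^{-4}+t^{-1}).$$

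By (\ref{a}), $\log a=\log|\nabla s|^2+\log(\alpha/i\,ds\wedge d\bar s)+w+\log t$. The Bochner formula and Theorem \ref{ricci} give $\Delta\log|\nabla s|^2\ge-C/t$, and $\Delta w=-R$. The Ricci form of $\alpha$ is a multiple of the pullback of the hyperbolic metric by the period map, so it is at most $C|s|^{-2}i\,ds\wedge d\bar s$ by the Schwarz-Pick lemma. Using $\tr_\omega\omega_B\le C$, we get
$$\Delta\log a\ge-Ct^{-1}-C\rho^{-2}T^{-1}.$$

Let $B=B(x,C_1\sqrt{T(x)})$. Since $|\nabla\rho|\le CT^{-1/2}$, this ball lies in $\{r/2\le\rho\le2r\}$ for large $r$. The fibres there have diameter at most $C\sqrt T$. So by Lemma \ref{dist}, for a large fixed $C_1$ the ball $B$ contains the preimage of an $\omega_B$-ball of radius one, and $|B|\ge c$. Also $(\log^+a)^2\le4Q(\omega_{sf})$. The mean value inequality on $B$, valid because $\Ric\ge-C/t$, now gives $\log a(x)\le C(r^{-2}+t^{-1/2})$. The lemma follows from (\ref{v}) and Proposition \ref{rate}.
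\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, part 3]
We first show that
\begin{equation}\label{distortion}
\big|d(x,y)-\sqrt t\,d_\infty(f(x),f(y))\big|\le CL.
\end{equation}
The finitely many discs $\{\rho\le\rho_1\}$ have diameter at most $CL$ for both $\omega_B$ and $t\omega_\infty$. So in any path in $\Sigma$ we may replace, one disc after another, the part between the first and last visits to the disc by a path of length at most $CL$.

Outside these discs, $\omega_B\le(1+Ct^{-1/2})t\omega_\infty$. Hence $d_B\le\sqrt t\,d_\infty+CL$, and (\ref{upper}) gives one half of (\ref{distortion}). For the other half, take a minimizing geodesic from $x$ to $y$. Its length is at most $C\sqrt t$. By Lemma \ref{dist}, its part in $\{\rho\le r\}$ has length at most $CrL$. Summing over dyadic values of $r$, we see that the integral of $\rho^{-2}+t^{-1/2}$ over its part in $U'\cap\{\rho\ge\rho_1\}$ is at most $CL$. By Lemma \ref{schwarz}, the part of its projection outside the discs has $t\omega_\infty$-length at most $d(x,y)+CL$. This proves (\ref{distortion}).

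Since $f$ is onto, the Gromov-Hausdorff distance between $(X,\omega)$ and $(\Sigma,\sqrt t\,d_\infty)$ is at most the supremum of the left side of (\ref{distortion}). It remains to bound it below by $cL$.

By (\ref{alpha}), near each centre $\omega_\infty$ is comparable to a rotationally symmetric metric whose circles of radius $r$ have length $\asymp r$. So $(\Sigma,d_\infty)$ is locally bi-Lipschitz to the plane. Thus a subset of $(\Sigma,\sqrt t\,d_\infty)$ of diameter $CL$ contains at most $C'\epsilon^{-2}$ points that are $\epsilon L/2$-separated, for $0<\epsilon<1$.

On the other hand, $(X,\omega)$ has a subset of diameter $CL$ containing at least $c\epsilon^{-3}$ points that are $\epsilon L$-separated. If $L=1$, take a unit ball and use bounded geometry. Otherwise take the region $\{|\sigma-10|\le1\}$ in a chart with infinite monodromy. By (\ref{riem}) and Corollary \ref{equiv}, the map $(\sigma,x)$ is $C/L$-Lipschitz on $\{|\sigma-10|\le2\}$, and it sends our region onto a fixed three-dimensional set. Passing from the finite cover $U$ to $X$ only changes the constants.

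For a small fixed $\epsilon$, these two counts show that the Gromov-Hausdorff distance is at least $\epsilon L/4$. Dividing by $\sqrt t$ and returning to normalized time completes the proof.
\end{proof}

\section{Generalizations and problems}\label{general}

\subsection{The other minimal surfaces}

\begin{proof}[Proof of Theorem \ref{all}]
If $\kappa=0$, the unnormalized flow converges smoothly and exponentially fast to a Ricci-flat metric \cite{Ca,ToZ}. The case $\kappa=1$ is Theorem \ref{main}. So let $\kappa=2$.

By \cite[Theorem 1.2]{ZZ}, the metrics $\tilde\omega(t)$ satisfy a uniform Sobolev inequality $\|g\|_{L^4}^2\le C(\|\nabla g\|_{L^2}^2+\|g\|_{L^2}^2)$. In particular, $\omega(t)$ is non-collapsed at scales up to $1$. Let $U$ be the preimage of a small neighbourhood of a point of the canonical model. Then $K_U$ is trivial, $U$ retracts onto a point or an $ADE$ configuration of $(-2)$-curves, and $|\nabla w|^2\le C/t$ for $w=\log(\omega^2/\Omega\wedge\overline\Omega)$ by Theorem \ref{ST}. The proof of Proposition \ref{curv}, with $\ell_*=1$, therefore gives $|\Rm(\omega(t))|\le C$. If $K_X$ is not ample, a $(-2)$-curve gives $\sup|\Rm(\omega(t))|\ge c$ as before.

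For the Ricci bound we use the normalized flow for a moment. Put $\xi=\Ric(\tilde\omega)+\tilde\omega$ and $S=\tr_{\tilde\omega}\xi$. Then $S$ is bounded, $(\partial_t-\Delta)S=|\xi|^2-S$, and $[\xi]=e^{-t}[\omega_0-\chi]$. Hence $S\ge-Ce^{-t}$ and $\int S=O(e^{-t})$, so $\int|S|\le Ce^{-t}$, as in \cite{ZZ}. By (\ref{square}), $\int|\xi|^2=\int S^2+O(e^{-2t})$. Therefore
$$\frac d{dt}\int S^2\le-2\int|\nabla S|^2+C\int S^2+Ce^{-2t}\le-3\int S^2+C\Big(\int|S|\Big)^2+Ce^{-2t},$$
where the second step uses the Sobolev inequality and interpolation between $L^1$ and $L^4$. It follows that $\int S^2+\int|\xi|^2\le Ce^{-2t}$.

For the unnormalized flow this says $\int_X|\Ric+\omega/t|^2\omega^2\le Ct^{-2}$. So $\int_{B(x,1)}|\Ric|^2\omega^2\le Ct^{-2}$ for every $x$. The parabolic mean value inequality at scale one gives $|\Ric|\le C/t$.
\end{proof}

\subsection{Further problems}

We do not claim that the rate $e^{-t/6}$ for the scalar curvature is optimal. We have also not classified the blow-up limits up to isometry. We expect Taub-NUT metrics at the unit charges, metrics of Atiyah-Hitchin type at the two ends of a fibre $I_b^*$, and ALG metrics at the non-multiple singular fibres with finite monodromy.

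The main remaining question is whether the Ricci curvature is bounded along (\ref{flow}) in every dimension when $K_X$ is semi-ample. We neither prove nor disprove this. Our argument uses complex dimension two in the comparison inequality (\ref{Q}), in the explicit models, and in the classification of the ALE limits.

\end{document}
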